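\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\All}{\mathcal{A}}
\newcommand{\Opt}{\mathcal{B}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\ctx}{\operatorname{ctx}}

\begin{document}
\title{Macro Schemes and String Attractors:\\ Approximation within a Factor $O(\log\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A bidirectional macro scheme parses a string into phrases, each of which is a letter or a copy of some other fragment of the string. Finding the smallest such parsing is NP-hard. The best ratio known to be achievable in polynomial time has been the $O(\log n)$ of LZ77, where $n$ is the length of the string. We give a deterministic polynomial-time algorithm that outputs $O(b\log\log\frac{4n}{b})$ phrases, where $b$ is the optimum. Its analysis rests on a new inequality which shows that the copies of any small macro scheme account for almost all repetitions of the string on all length scales at once. By a separate argument, we approximate the smallest string attractor within a factor $O(\log\log n)$ in randomized polynomial time; here, too, the previous ratio was $O(\log n)$.
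\end{abstract}

\section{Introduction}

Macro schemes were introduced by Storer and Szymanski~\cite{SS82} as a general model of dictionary compression. In a bidirectional macro scheme, the input is cut into phrases, and every phrase is either an explicit letter or a pointer to another occurrence of the phrase, on its left or on its right. The only restriction is that the string can be decoded. The minimum number $b$ of phrases is, up to a constant factor, a lower bound on the size of the LZ77 and LZ78 parsings, of every grammar or collage system, and of the run-length Burrows--Wheeler transform (see~\cite{Navarro21,NOP21}). Computing $b$ is NP-hard~\cite{Gallant82,SS82}.

Parsing algorithms are usually compared with the smallest grammar, following Charikar et al.~\cite{Charikar05}. Badkobeh et al.~\cite{Badkobeh17} showed that LZD and LZMW, two successful variants of LZ78, can be worse than the smallest grammar by a factor $\Omega(n^{1/3})$ on strings of length $n$, and they asked for parsing algorithms with better guarantees. For general parsings the smallest grammar is a weak benchmark, since LZ77 is never larger~\cite{Charikar05,Rytter03}. The natural benchmark is the best parsing of all, of size $b$.

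Against this benchmark, the known polynomial-time guarantees are logarithmic at best. Navarro, Ochoa, and Prezza~\cite{NOP21} proved that LZ77 has $O(b\log\frac{2n}{b})$ phrases and that it loses a factor $\Omega(\log n)$ on Fibonacci words. Their lex-parse obeys the same upper bound, and it also can lose a factor $\Omega(\log n)$~\cite{SF26}. Shibata and Bannai~\cite{SB26a} showed that macro schemes are equivalent, up to a factor $4$, to systems of substring equations. Very recently~\cite{SB26b}, they used a greedy algorithm on such systems to obtain the ratio $4(1+\ln n)$ in polynomial time, and constant ratios in exponential time.

The situation is the same for the size $\gamma=O(b)$ of the smallest string attractor, introduced by Kempa and Prezza~\cite{KP18}. Computing $\gamma$ is APX-hard, and the best known ratio is the $O(\log n)$ inherited from set cover~\cite{KP18,KPPR18}.

This paper improves both ratios exponentially. We prove the following.
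\begin{enumerate}
\item A macro scheme with $O(b\log\log\frac{4n}{b})$ phrases can be computed in deterministic polynomial time (Theorem~\ref{thm:main}). To our knowledge, this is the first polynomial-time parsing whose worst-case ratio to the optimum is asymptotically better than that of LZ77. By~\cite{SB26a}, the same ratio follows for the smallest system of substring equations.
\item An attractor of expected size $O(\gamma\log\log n)$ can be computed in expected polynomial time (Theorem~\ref{thm:attractor}). This does not follow from the first result, because $b/\gamma$ can be $\Omega(\log n)$~\cite{BFIKMN21}.
\end{enumerate}

The known analyses lose a logarithm because they pay $O(b)$ phrases on each of the $\log n$ length scales. An optimal scheme can do better because one copy can work on every scale: its middle part on the largest one, and the parts ever closer to its ends on the smaller ones. We measure this work by a potential. For each $r$, we pretend that all equalities between contexts of radius $8r$ are known, count the equalities between contexts of radius $r$ that are still unexplained, and divide by $r$. Initially the sum over all scales is only $O(b\log n)$, and our main inequality says that an optimal scheme reduces it to $O(b)$. Hence a greedy algorithm reaches $O(b)$ in $O(b\log\log n)$ steps. When it stops, we remove the pretence by induction on the scale. Only periodic fragments obstruct the induction, and the same inequality shows that they cost $O(b)$ further copies.

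The rest of this section fixes the notation. Section~\ref{sec:greedy} proves the inequality and analyzes the greedy algorithm, and Section~\ref{sec:parsing} turns its output into a macro scheme. Section~\ref{sec:attractor} treats attractors, and Section~\ref{sec:conclusion} lists what remains open.

\subsection{Preliminaries.}

We fix a string $s=s[1..n]$ with $n\ge4$ and write $[i..j]=\{k\in\mathbb Z\colon i\le k\le j\}$. Logarithms are binary. A \emph{scale} is a number $r\in\{1,2,4,\ldots\}$, and $\sum_r$ denotes a sum over all scales. We imagine $s$ padded on both sides with infinitely many distinct new letters, so that the \emph{context} $\ctx_r(x)=s[x{-}r..x{+}r]$ is always defined.

The smallest period of a string $w$ is $\per(w)$, and the \emph{root} of $w$ is its prefix of that length. A root is primitive, that is, its rotations are pairwise distinct. We use the theorem of Fine and Wilf in the following standard form.

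\begin{lemma}[see~\cite{FW65}]\label{lem:fw}
If a fragment of $w$ of length at least $\per(w)+q$ has period $q$, then $\per(w)$ divides $q$. In particular, if two fragments $v,w$ of a string overlap in at least $\per(v)+\per(w)$ positions, then $\per(v)=\per(w)$ and this number is a period of their union.
\end{lemma}

\begin{definition}
A \emph{(bidirectional) macro scheme}~\cite{SS82} is a partition of $s$ into phrases. Each phrase is an explicit letter or a \emph{copy} $s[i..i{+}\ell{-}1]$ of an equal fragment $s[j..j{+}\ell{-}1]$; in the latter case, position $i+t$ \emph{refers} to position $j+t$ for $0\le t<\ell$. Following the references from any position must lead to an explicit letter. The minimum number of phrases is denoted by $b$.
\end{definition}

\begin{definition}
An \emph{equation} (cf.~\cite{GKRRW20,SB26a}) is a triple $(i,j,\ell)$ with $i\ne j$, $\ell\ge1$, and $s[i..i{+}\ell{-}1]=s[j..j{+}\ell{-}1]$. These two fragments are its \emph{sides}. Its \emph{links} are the pairs $\{i+t,j+t\}$ for $0\le t<\ell$; this link has \emph{left margin} $t$ and \emph{right margin} $\ell-1-t$. For a set $E$ of equations, $E[a,c]$ is the set of links that have left margin at least $a$ and right margin at least $c$ in some equation of $E$. We put $E[r]=E[r,r]$ and $e[r]=\{e\}[r]$.
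\end{definition}

Let $\All$ be the set of all equations. Thus $\All[r]$ joins every two positions with equal contexts of radius $r$. We fix a macro scheme with $b$ phrases and denote by $\Opt$ the set of at most $b$ equations given by its copies. The set $\Opt$ appears only in the analysis.

For a set $X$ of links, let $\kappa(X)$ be the number of connected components of the graph $([1..n],X)$. The \emph{gain} of $X$ over $Y$ is
\[
\Delta(X\mid Y)=\kappa(Y)-\kappa(X\cup Y).
\]
Since $n-\kappa$ is the rank function of a graphic matroid, we have
\begin{equation}\label{eq:super}
\kappa(X)+\kappa(Y)\le\kappa(X\cap Y)+\kappa(X\cup Y).
\end{equation}
Moreover, $\Delta(X\mid Y)$ is non-decreasing and subadditive in $X$, and non-increasing in $Y$. Translating all links of a set by the same offset, within $[1..n]$, does not change $\kappa$.

\begin{example}
The string $abaababaabaab$ has the macro scheme $abaaba\cdot b\cdot a\cdot abaab$ with the equations $E=\{(1,6,6),(9,1,5)\}$. Here $\kappa(E[0])=2$, while $E[2]=\{\{3,8\},\{4,9\},\{3,11\}\}$ and $\kappa(E[2])=10$.
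\end{example}

In each phrase of the optimal scheme, all but at most $2r$ positions refer along a link of $\Opt[r]$. Following references from any position, we reach one of these exceptional positions. Therefore,
\begin{equation}\label{eq:count}
\kappa(\All[r])\le\kappa(\Opt[r])\le 2br\qquad\text{for }r\ge1.
\end{equation}

\section{Approximating the Smallest Macro Scheme}\label{sec:greedy}

This section and the next one prove our main result.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a string of length $n$ whose smallest macro scheme has $b$ phrases, outputs a macro scheme with $O(b\log\log\frac{4n}{b})$ phrases.
\end{theorem}

We start with the inequality on which the proof is based. It holds for every superset of $\Opt$, however large, and we will apply it to two different supersets. Its proof is a coarse relative of the classical connection between second differences of the substring complexity and bispecial factors~\cite{Cassaigne97}.

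\begin{lemma}\label{lem:key}
For every set of equations $E\supseteq\Opt$, we have
\[
\sum_r \frac1r\,\Delta\bigl(E[r]\bigm| E[8r]\cup\Opt[r]\bigr)\le 120\,b.
\]
\end{lemma}
\begin{proof}
The sets $E[a,c]$ with the same sum $a+c=m$ are translates of one another. Denote their common value of $\kappa$ by $k(m)$. For a scale $m$, put
\[
X=E[m,m]\cup\Opt[m,0],\qquad Y=E[m,m]\cup\Opt[0,m],\qquad d(m)=\Delta(E[m,0]\mid X)+\Delta(E[0,m]\mid Y).
\]
Since $X\subseteq E[m,0]$ and $Y\subseteq E[0,m]$, we have $d(m)=\kappa(X)+\kappa(Y)-2k(m)$.

The set $X\cap Y$ contains $E[m,m]$, so $\kappa(X\cap Y)\le k(2m)$. The set $X\cup Y$ contains \emph{all} links of every equation of $\Opt$ of length at least $2m$, because each of them has a margin of at least $m$ on one side. Following references, we see that every component of $X\cup Y$ contains a position of a phrase shorter than $2m$. Hence $\kappa(X\cup Y)\le\Lambda(m)$, where $\Lambda(m)$ is the total length of those phrases. By~\eqref{eq:super},
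\[
\frac{d(m)}{m}\le 2\left(\frac{k(2m)}{2m}-\frac{k(m)}{m}\right)+\frac{\Lambda(m)}{m}.
\]
We sum over all scales $m$. As $k(m)\le n$, the first term telescopes to $-2k(1)<0$. A phrase of length $\ell$ contributes $\ell/m$ to the second term for every scale $m>\ell/2$, which is at most $4$ in total. Thus
\begin{equation}\label{eq:d}
\sum_m d(m)/m\le 4b.
\end{equation}

Now fix a scale $r$ and consider the pairs
\[
(a_0,c_0),\ldots,(a_4,c_4)\;=\;(r,r),\ (3r,r),\ (3r,5r),\ (11r,5r),\ (11r,21r).
\]
Each pair arises from the previous pair $(a_h,c_h)$ by increasing one coordinate by $m_h=a_h+c_h=2^{h+1}r$. Write $E_h=E[a_h,c_h]$ and $\Opt_h=\Opt[a_h,c_h]$. Up to a translation, $\Delta(E_h\mid E_{h+1}\cup\Opt_h)$ is one of the two terms of $d(m_h)$. Since $E_{h+1}\subseteq E_h$ and $\Opt_h\subseteq\Opt_0$, we obtain
\[
\kappa(E_{h+1}\cup\Opt_0)-\kappa(E_h\cup\Opt_0)=\Delta(E_h\mid E_{h+1}\cup\Opt_0)\le d(m_h).
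\]
Adding these inequalities for $h\in[0..3]$, and using $E_4\subseteq E[8r]$, gives
\[
\Delta\bigl(E[r]\bigm| E[8r]\cup\Opt[r]\bigr)\le d(2r)+d(4r)+d(8r)+d(16r).
\]
By~\eqref{eq:d}, the sum in the statement is at most $(2+4+8+16)\cdot4b$.
\end{proof}

\paragraph{The greedy stage.}
The \emph{potential} of a set $S$ of equations is
\[
\Phi(S)=\sum_r\frac1r\,\Delta\bigl(\All[r]\bigm|\All[8r]\cup S[r]\bigr)=\sum_r\frac{\kappa(\All[8r]\cup S[r])-\kappa(\All[r])}{r}.
\]
Only the scales $r<n$ contribute. Adding an equation $e$ to $S$ decreases the potential by
\begin{equation}\label{eq:decrease}
\sum_r\frac1r\,\Delta\bigl(e[r]\bigm|\All[8r]\cup S[r]\bigr).
\end{equation}
We start with $S=\emptyset$. While some equation decreases $\Phi(S)$ by more than $\frac1{32}$, we add one that decreases it the most. This is the usual greedy rule for submodular covering~\cite{Wolsey82}. It is applied in~\cite{SB26b} essentially to $\kappa(S[0])$, whose initial value $n$ is the source of the logarithmic ratio.

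\begin{definition}
A set $Z$ of equations is \emph{saturated} if $\Delta(e[r]\mid\All[8r]\cup Z[r])\le r/32$ for every equation $e$ and every scale $r$.
\end{definition}

Every superset of a saturated set is saturated.

\begin{lemma}\label{lem:greedy}
The greedy stage takes polynomial time and returns a saturated set of $O(b\log\log\frac{4n}b)$ equations.
\end{lemma}
\begin{proof}
Saturation follows from~\eqref{eq:decrease} and the stopping rule. By~\eqref{eq:count},
\[
\Phi(\emptyset)\le\sum_r\frac{\min(16br,n)}{r}=O\Bigl(b\log\frac{2n}{b}\Bigr).
\]
Lemma~\ref{lem:key} with $E=\All$ gives $\Phi(S\cup\Opt)\le\Phi(\Opt)\le120b$ for every $S$. By subadditivity of gains, some equation of $\Opt$ decreases $\Phi(S)$ by at least $(\Phi(S)-120b)/b$. So, as long as $\Phi(S)-120b$ is positive, each step multiplies it by at most $1-1/b$. After $O(b\log\log\frac{4n}b)$ steps, either the algorithm has stopped or $\Phi(S)\le121b$. In the latter case at most $32\cdot121b$ steps remain. Each step evaluates $\Phi$ for $O(n^3)$ candidate equations, which takes polynomial time.
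\end{proof}

\section{From Saturated Sets to Parsings}\label{sec:parsing}

The potential grants the links of $\All[8r]$ for free, so a saturated set need not yet describe $s$. In this section we prove the two lemmas below. Together with Lemma~\ref{lem:greedy}, they give Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:repair}
Given a saturated set $S$, one can compute in polynomial time a set $Z\supseteq S$ with $|Z|\le|S|+O(b)$ and $\kappa(Z[0])\le16b$.
\end{lemma}

\begin{lemma}\label{lem:convert}
Given a set $Z$ of equations, one can compute in polynomial time a macro scheme with at most $8|Z|+6\kappa(Z[0])+1$ phrases.
\end{lemma}

\paragraph{The invariant.}
We start with $Z=S$ and go through the scales in decreasing order, occasionally adding equations to $Z$. Write $x\sim_r y$ if $x$ and $y$ are connected in $Z[r]$, and $x\approx_r y$ if they are connected in $\All[8r]\cup Z[r]$. Either relation implies $\ctx_r(x)=\ctx_r(y)$. Shifting a path of links shows that
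\begin{equation}\label{eq:shift}
x\sim_{2r}y\quad\text{implies}\quad x+t\sim_r y+t\ \text{ for all }t\in[-r..r].
\end{equation}
Let $u_r$ be the string whose $x$th letter is the $\sim_r$-class of $x$. Note that $s$ is a letter-to-letter image of $u_r$, and $u_r$ is a letter-to-letter image of $u_{2r}$. Enlarging $Z$ also replaces $u_r$ by a letter-to-letter image. Such images preserve periods.

\begin{definition}
A position $x$ is \emph{$r$-deep} if $\per(\ctx_{6r}(x))\le r/32$. The set $Z$ is \emph{complete at scale $r$} if the following conditions hold:
\begin{itemize}
\item[(a)] if $\ctx_{8r}(x)=\ctx_{8r}(y)$ and $x$ is not $r$-deep, then $x\sim_r y$;
\item[(b)] if $x$ is $r$-deep, then $\per(u_r[x{-}r..x{+}r])\le r/16$.
\end{itemize}
\end{definition}

Every set is complete at the scales $r\ge n$, where all contexts contain padding letters. Completeness is preserved when $Z$ grows. Condition~(a) has the following consequence:
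\begin{itemize}
\item[(c)] a $\sim_r$-class that contains no $r$-deep position is an entire $\approx_r$-class.
\end{itemize}

In Lemmas~\ref{lem:aperiodic}--\ref{lem:align}, \emph{we assume that $Z$ is saturated and complete at scale $2r$}. We first deal with contexts that have no short period.

\begin{lemma}\label{lem:aperiodic}
If $\ctx_{3r}(x)=\ctx_{3r}(y)$ and $\per(\ctx_{\lfloor5r/2\rfloor}(x))>r/16$, then $x\sim_r y$.
\end{lemma}
\begin{proof}
Let $x\ne y$. Call $t\in[-r..r]$ \emph{bad} if $\per(\ctx_{2r}(x+t))\le r/16$. Suppose that there are bad values $t_1\le-r/2$ and $t_2\ge r/2$. Their two contexts overlap in more than $2r$ positions. By Lemma~\ref{lem:fw}, their union has a period at most $r/16$. This is impossible, as the union contains $\ctx_{\lfloor5r/2\rfloor}(x)$.

Hence there is a set $T\subseteq[-r..r]$ of $\lfloor r/16\rfloor+1$ consecutive values, none of which is bad. The contexts $\ctx_{2r}(x+t)$ for $t\in T$ are pairwise distinct, since two equal ones would have a period at most $r/16$.

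Let $e$ be the equation with sides $\ctx_{3r}(x)$ and $\ctx_{3r}(y)$. The links $\{x+t,y+t\}$ for $t\in T$ belong to $e[2r]$. If each of them joined two different $\approx_{2r}$-classes, then, because their contexts are distinct, the gain of $e[2r]$ over $\All[16r]\cup Z[2r]$ would be at least $|T|>2r/32$. This contradicts saturation. So $x+t\approx_{2r}y+t$ for some $t\in T$. As $t$ is not bad, the $\sim_{2r}$-class of $x+t$ contains no $2r$-deep position. By~(c), $x+t\sim_{2r}y+t$, and \eqref{eq:shift} gives $x\sim_r y$.
\end{proof}

\paragraph{Periodic fragments.}
An \emph{$r$-run} is a fragment $R=s[i..j]$ of length at least $5r$ such that $\per(R)\le r/16$ and $R$ cannot be extended in either direction with the same period. Such fragments exist only for $r\ge16$, so the fractions of $r$ used as offsets below are integers. The \emph{interior} of $R$ is $[i{+}\frac{3r}2..j{-}\frac{3r}2]$; it has at least $2r$ positions. The \emph{trace} of $R$ is the restriction of $u_r$ to the interior.

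\begin{lemma}\label{lem:trace}
The smallest period of the trace of an $r$-run $R$ is at most $r/8$ and is a multiple of $\per(R)$.
\end{lemma}
\begin{proof}
Let $R=s[i..j]$ and $\pi=\per(R)$. Let $e=(i,i+\pi,|R|-\pi)$ be the equation stating that $R$ has period $\pi$. Consider any block of $r/8+1$ consecutive positions in $J=[i{+}2r..j{-}2r]$; note that $|J|\ge r$. The set $e[2r]$ has $r/8+1-\pi>2r/32$ links inside the block, and they form a forest. By saturation, the block contains positions $x<x'$ with $x\approx_{2r}x'$.

We claim that $u_r[x{-}r..x{+}r]$ has a period at most $r/8$. If $x\sim_{2r}x'$, then $x'-x$ is such a period by~\eqref{eq:shift}. Otherwise, (c) gives a $2r$-deep position $y$ with $x\sim_{2r}y$. Then $u_r[x{-}r..x{+}r]=u_r[y{-}r..y{+}r]$ by~\eqref{eq:shift}, and the claim follows from~(b) at scale $2r$.

Every block in $J$ thus contains the center of a window of $u_r$ of radius $r$ with a period at most $r/8$. Consecutive windows overlap in more than $r/4$ positions, and together they cover the interior of $R$. By Lemma~\ref{lem:fw}, the smallest period $p$ of the trace is at most $r/8$. Since $p$ is also a period of $s$ on the interior, the same lemma shows that $\pi$ divides $p$.
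\end{proof}

\begin{lemma}\label{lem:align}
Let $R=s[i..j]$ and $R'=s[i'..j']$ be $r$-runs with $s[i{-}2r..i{+}5r{-}1]=s[i'{-}2r..i'{+}5r{-}1]$. Then $i+t\sim_r i'+t$ whenever $i+t$ and $i'+t$ lie in the interiors of $R$ and $R'$, respectively. The mirror statement holds for the right ends.
\end{lemma}
\begin{proof}
For $t\in[\frac{3r}2..2r{-}1]$, we have $\ctx_{3r}(i+t)=\ctx_{3r}(i'+t)$. The fragment $\ctx_{5r/2}(i+t)$ contains position $i-1$ and at least $4r$ positions of $R$. By Lemma~\ref{lem:fw} and the maximality of $R$, its smallest period exceeds $r/16$. So, by Lemma~\ref{lem:aperiodic}, the two traces have a common prefix of length $r/2$. Their smallest periods are at most $r/8$, and hence equal by Lemma~\ref{lem:fw}. Therefore one trace is a prefix of the other.
\end{proof}

\paragraph{Repairs.}
Two things can still go wrong: a trace may have a longer period than its run, and runs with the same root may have unrelated traces. We repair these defects as late as possible, when the period concerned is comparable with the scale. This timing is what allows Lemma~\ref{lem:key} to pay for them.

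Group the $r$-runs into \emph{orbits}: two runs are in the same orbit if the roots of their traces are rotations of each other. The runs in one orbit share the smallest period $\pi$, the root up to rotation, and the smallest trace period $p$. An orbit is \emph{long} if one of its runs has length greater than $12r$. In each long orbit, choose a \emph{center}, that is, a position $x$ such that $\ctx_{6r}(x)$ lies within a run of the orbit. With the orbits fixed, we add the following equations, called \emph{repairs}, to $Z$.
\begin{enumerate}
\item For every long orbit with $p>r/16$ and center $x$, add the equation with sides $\ctx_{5r}(x)$ and $\ctx_{5r}(x+\pi)$.
\item For every root, up to rotation, of length $\pi$ with $r/32<\pi\le r/16$, let $x_1,\ldots,x_m$ be the centers of the long orbits whose runs have this root. Move each center by less than $\pi$ so that the strings $\ctx_{5r}(x_h)$ become equal. For $h\in[2..m]$, add the equation with sides $\ctx_{5r}(x_1)$ and $\ctx_{5r}(x_h)$.
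\end{enumerate}

\begin{lemma}\label{lem:step}
If $Z$ is saturated and complete at scale $2r$, then after the repairs at scale $r$ it is complete at scale $r$.
\end{lemma}
\begin{proof}
Lemmas~\ref{lem:aperiodic}--\ref{lem:align} apply both before and after the repairs. A repair of type~1 gives $u_r[x{-}4r..x{+}4r]$ the period $\pi$. By Lemma~\ref{lem:fw}, the whole trace of this run gets period $\pi$. So do the traces of all other runs in the orbit, since they were fragments of the same periodic string and undergo the same letter-to-letter map. Hence every run longer than $12r$ now has a trace with period at most $r/16$, which gives~(b).

If such a run has $\pi>r/32$, then its smallest trace period, a multiple of $\pi$, must equal $\pi$. Moreover, after the repairs of type~2, all such runs with the same root up to rotation lie in one orbit.

For~(a), let $\ctx_{8r}(x)=\ctx_{8r}(y)$, where $x$ is not $r$-deep. By Lemma~\ref{lem:aperiodic}, we may assume that $\ctx_{5r/2}(x)$ lies within an $r$-run $R$. Then $\ctx_{5r/2}(y)$ lies within an $r$-run $R'$ with the same period $\pi$.

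Suppose first that $\ctx_{6r}(x)$ does not lie within $R$; say, $R$ starts at $i>x-6r$. Then $s[i{-}2r..i{+}5r{-}1]$ lies within $\ctx_{8r}(x)$, the run $R'$ starts at $i+y-x$, and Lemma~\ref{lem:align} gives $x\sim_r y$.

Otherwise, both runs are longer than $12r$, and $\pi>r/32$ because $x$ is not $r$-deep. So $u_r[x..x{+}\pi{-}1]$ and $u_r[y..y{+}\pi{-}1]$ are rotations of each other. Both are mapped onto the same primitive string $s[x..x{+}\pi{-}1]$. Hence the rotation is trivial and $x\sim_r y$.
\end{proof}

\begin{lemma}\label{lem:count}
The total number of repairs over all scales is $O(b)$.
\end{lemma}
\begin{proof}
Call a fragment $R$ \emph{marked} if, for some scale $r$, it is an $r$-run and some side of an equation of $\Opt$ has more than $8r$ positions inside $R$ and fewer than $4r$ outside. If this side has length $\ell$, then $R$ covers more than two thirds of it and $\per(R)<\ell/128$. By Lemma~\ref{lem:fw} and maximality, two runs marked by the same side coincide. So there are at most $2b$ marked runs in total. An orbit is \emph{clean} if it contains no marked run.

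Let $G$ be the set of all repairs, $G_r$ the set of those made at scale $r$, and $G_{>r}$ the set of those made earlier. Put $E=\Opt\cup G$ and
\[
g_r=\Delta\bigl(E[4r]\bigm|E[32r]\cup\Opt[4r]\bigr).
\]
Lemma~\ref{lem:key} gives $\sum_r g_r/r\le480b$. Fix a scale $r\ge16$ and put $X=G_{>r}[4r]\cup\Opt[4r]$. Repairs at scales up to $r$ have length at most $10r+1$, so $E[32r]\cup\Opt[4r]\subseteq X$. Therefore
\begin{equation}\label{eq:g}
g_r\ge\Delta(G_r[4r]\mid X).
\end{equation}

To bound this gain from below, we find a quantity that the links of $X$ preserve. Call $x$ \emph{inner} if $\ctx_{4r}(x)$ lies within an $r$-run; this run is then unique. The \emph{label} of an inner position $x$ is $u_r[x..x{+}r/4]$, taken just before the repairs at scale $r$. By Lemmas~\ref{lem:fw} and~\ref{lem:trace}, the root of the label is a rotation of the root of the trace. So the label determines the orbit. Also, in a run with smallest trace period $p$, any $p$ consecutive inner positions have distinct labels.

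Let $\{x,y\}\in X$, where $x$ is an inner position of an unmarked run $R=s[i..j]$. We claim that $y$ is inner and has the same label as $x$. It is inner because $\ctx_{4r}(x)=\ctx_{4r}(y)$. If the link comes from $G_{>r}$, then the labels agree because $G_{>r}\subseteq Z$. If it comes from an equation of $\Opt$, then the corresponding side contains $\ctx_{4r}(x)$, and so has more than $8r$ positions in $R$. As $R$ is unmarked, the side extends at least $2r$ positions beyond one end of $R$, say the left one. It then contains $s[i{-}2r..x{+}4r]$, and hence $s[i{-}2r..i{+}5r{-}1]$. So the run of $y$ starts at $i+y-x$, and Lemma~\ref{lem:align} shows that the labels agree. This proves the claim.

By induction along a path, the component of $X$ containing an inner position of a clean orbit consists of inner positions with one and the same label. We now count the two types of repairs separately.

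\emph{Type 1.} For a repair in a clean orbit, the positions $x,\ldots,x+p-1$ lie in $p$ different components of $X$, and $G_r[4r]$ connects those that are congruent modulo $\pi$. Since $p>r/16\ge\pi$ and $\pi$ divides $p$, this gains $p-\pi\ge p/2>r/32$. Different orbits involve different components of $X$, so these gains add up. By~\eqref{eq:g}, there are at most $32g_r/r$ such repairs at scale $r$.

A repair in any other orbit is charged to a marked run $R$ of that orbit. Afterwards, the trace of $R$ has period $\per(R)$. By Lemmas~\ref{lem:fw} and~\ref{lem:trace}, this remains true at every smaller scale $r'$ at which $R$ is an $r'$-run, and there $\per(R)\le r'/16$. So $R$ is never charged again, and there are at most $2b$ such repairs.

\emph{Type 2.} Suppose that $c$ of the $m$ long orbits of a root are clean. If $c\ge1$, then for each $t\in[0..\pi{-}1]$ the set $G_r[4r]$ connects the $c$ positions $x_h+t$ that belong to clean orbits. All these $c\pi$ positions have distinct labels, so the gain is at least $(c-1)\pi\ge(c-1)r/32$. The gains of different roots add up. By~\eqref{eq:g}, the sum of $\max(c-1,0)$ over the roots treated at scale $r$ is at most $32g_r/r$.

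The number of repairs for the root is $m-1\le\max(c-1,0)+(m-c)$. Each root is treated at one scale only, so the terms $m-c$ sum to at most $2b$ over all roots and scales.

Altogether, there are at most $64\sum_r g_r/r+4b=O(b)$ repairs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
We make the repairs at all scales $r<n$ in decreasing order. They depend only on $s$ and $Z$ and are computed in polynomial time. By Lemma~\ref{lem:count}, $|Z|\le|S|+O(b)$. By Lemma~\ref{lem:step}, the final set $Z$ is complete at scale~$1$. No position is $1$-deep, so (a) and~\eqref{eq:count} give $\kappa(Z[0])\le\kappa(Z[1])\le\kappa(\All[8])\le16b$.
\end{proof}

\paragraph{Orienting the equations.}
Lemma~\ref{lem:convert} is, up to constants, the conversion of Shibata and Bannai~\cite{SB26a}. We include a short proof to keep the paper self-contained.

\begin{proof}[Proof of Lemma~\ref{lem:convert}]
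Write $k=\kappa(Z[0])$, and let $L$ be the total length of the equations. Scan the links equation by equation, from left to right within each equation. Discard a link if its ends are already connected by earlier links. Exactly $L-(n-k)$ links are discarded, and the kept ones form a spanning forest.

For comparison, run the same scan without the first link of each equation. This second scan discards at least $L-|Z|-n$ links. If it discards a link, then the first scan discards both this link and the preceding link of the same equation: use the connecting path and its shift by $-1$. So, in each maximal group of consecutive links of an equation discarded by the first scan, the second scan fails to discard the first link. Hence there are at most $|Z|+k$ such groups, and the kept links form at most $2|Z|+k$ groups. Each of the latter is the set of links of an equation $(i,j,\ell)$, where we may assume $i<j$.

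Start with the array $f=(1,2,\ldots,n)$. For every kept link $\{x,y\}$, in the order of the scan, swap $f[x]$ and $f[y]$. Each swap merges two cycles of the permutation $f$. In the end, the cycles are the $k$ components of $Z[0]$, and in particular $s[f[x]]=s[x]$ for all $x$.

Consider the swaps of one group $(i,j,\ell)$. If $\ell\le j-i$, they exchange two blocks of the array. Otherwise, they move $f[j..j{+}\ell{-}1]$ left by $j-i$ and place a rotation of $f[i..j{-}1]$ after it. In both cases, the array is cut in at most four places and the pieces are rearranged. So the final array consists of at most $4(2|Z|+k)+1$ blocks of consecutive integers.

Make one position of each cycle an explicit letter, and let every other position $x$ refer to $f[x]$. This makes at most $2k$ further cuts and yields a valid macro scheme of the stated size.
\end{proof}

\section{Approximating the Smallest Attractor}\label{sec:attractor}

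For a nonempty substring $v$ of $s[1..n]$, let $\cov(v)$ be the set of positions that lie in some occurrence of $v$. An \emph{attractor}~\cite{KP18} is a set of positions that meets $\cov(v)$ for every $v$. Let $\gamma$ be its minimum size.

\begin{theorem}\label{thm:attractor}
There is a randomized algorithm that runs in expected polynomial time and always outputs an attractor, whose expected size is $O(\gamma\log\log n)$.
\end{theorem}

We round the natural linear program by oversampling, as in the construction of small $\varepsilon$-nets by Aronov, Ezra, and Sharir~\cite{AES10}. What has to be shown is that the up to $n^2$ constraints are implied by $\gamma\log^{O(1)}n$ constraints of comparable weight.

Call $v$ \emph{essential} if its occurrences are pairwise disjoint. If two occurrences of $v$ overlap, then their union $v'$ is longer than $v$ and $\cov(v')\subseteq\cov(v)$. So it is enough to meet $\cov(v)$ for all essential $v$. We first cut these strings consistently, following the idea of string synchronizing sets~\cite{KK19}.

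\begin{lemma}\label{lem:cuts}
Every essential $v$ can be assigned a factorization $v=v_1v_2$, with possibly empty parts, so that the following holds. For each position $x$, the occurrences of essential strings that contain $x$ are cut at only $O(\log^2n)$ distinct places of $s$.
\end{lemma}
\begin{proof}
Strings of length $1$ are cut arbitrarily. For each scale $\ell\le n$, we cut the strings with $2\ell\le|v|<4\ell$ so that every window of $s$ of length $8\ell$ receives $O(\log n)$ cuts. Call a string of length $\ell$ \emph{periodic} if it has a period at most $\ell/3$.

Select each non-periodic substring of length $\ell$ independently with probability $\min(1,C\log n/\ell)$, for a large constant $C$. If $v$ has no periodic substring of length $\ell$, then it has more than $\ell/3$ distinct substrings of that length. By Chernoff and union bounds, there is a selection in which every such $v$ contains a selected string, and every window contains $O(\log n)$ distinct selected strings. Cut $v$ just before a selected string. A non-periodic string occurs $O(1)$ times in a window, so each window receives $O(\log n)$ of these cuts.

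Now suppose that $v$ contains a periodic substring of length $\ell$, with smallest period $\pi$. In every occurrence of $v$, it extends to a maximal fragment of $s$ with period $\pi$. By Lemma~\ref{lem:fw}, distinct maximal fragments with length at least $\ell$ and smallest period at most $\ell/3$ overlap in fewer than $2\ell/3$ positions. So $O(1)$ of them meet any window.

If the period breaks inside $v$, cut $v$ at a place where it breaks; this is an end of the maximal fragment. Otherwise, $v$ has period $\pi$. Being essential, it always starts fewer than $\pi$ positions after the start of the maximal fragment. Cut $v$ before the first occurrence of the lexicographically least rotation of its root. This is one of the first two occurrences of that rotation in the maximal fragment. In both cases, each window receives $O(1)$ cuts.
\end{proof}

\begin{lemma}\label{lem:family}
Let $h\ge1$, and let $W$ be a multiset of positions such that every $\cov(v)$ contains at least $2h$ elements of $W$. Regard equal elements of $W$ as distinct. Then there is a family of $O(h|W|\log^3n)$ subsets of $W$, each of size $h$, such that $\cov(v)$ contains one of them for every essential $v$.
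\end{lemma}
\begin{proof}
Let $v=v_1v_2$ be as in Lemma~\ref{lem:cuts}. At least $h$ elements of $W$ lie in the $v_1$-parts of the occurrences of $v$, or at least $h$ lie in the $v_2$-parts. By symmetry, we treat only the strings of the first kind.

Let $P$ be the set of pairs $(x,a)$ such that $x\in W$ lies in the $v_1$-part of an occurrence of some essential $v$, and this part ends at position $a$. By Lemma~\ref{lem:cuts}, $|P|=O(|W|\log^2n)$. Order $P$ lexicographically by the suffixes $s[a{+}1..n]$, breaking ties in a fixed way. For a string $w$, let $P(w)$ be the ordered list of those $(x,a)\in P$ for which $w$ is a suffix of $s[1..a]$ and $a-x<|w|$.

The pairs of $P(v_1)$ for which $s[a{+}1..n]$ starts with $v_2$ are consecutive in this list, and there are at least $h$ of them. Their first components lie in $\cov(v)$, and they are distinct elements of $W$ because the occurrences of $v$ are disjoint. So it suffices to count the distinct blocks of $h$ consecutive pairs over all lists $P(w)$.

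Consider the trie of the reversed prefixes of $s$, whose nodes are the substrings $w$. It has at most $n$ leaves. Decompose it into heavy paths~\cite{ST83}, so that every path from the root meets $O(\log n)$ of them. The nodes $w$ with $(x,a)\in P(w)$ form a downward path. So, if we walk down every heavy path and maintain $P(w)$ starting from the empty list, each pair is inserted and deleted $O(\log n)$ times in total. Each update creates at most $h$ new blocks. This gives $O(h|P|\log n)$ blocks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attractor}]
Minimize $\sum_x y_x$ subject to $y\ge0$ and $\sum_{x\in\cov(v)}y_x\ge1$ for all $v$. This linear program has polynomial size, and its value satisfies $1\le\gamma^*\le\gamma$. Put $h=\lceil\log n\rceil$. For a large constant $C$, form $W$ by drawing $\lceil Ch\gamma^*\rceil$ positions independently, with probabilities $y_x/\gamma^*$. By Chernoff and union bounds, $W$ satisfies the assumption of Lemma~\ref{lem:family} with probability at least $\frac12$. We repeat until it does.

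Now keep each element of $W$ independently with probability $\min(1,6\ln h/h)$. In expectation, $O(\gamma\log\log n)$ elements are kept. Each of the $O(\gamma h^5)$ subsets given by Lemma~\ref{lem:family} is missed with probability at most $h^{-6}$, and adding one element from every missed subset would give an attractor. So the kept set has a completion of expected size $O(\gamma/h)$. The greedy set cover algorithm finds a completion that is at most $O(\log n)$ times larger than the smallest one. It therefore adds $O(\gamma)$ positions in expectation.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that the logarithmic loss of LZ77 against the optimal macro scheme is not inherent in polynomial-time parsing. We have not determined the best possible ratio. The known hardness results for attractors and for systems of substring equations exclude only constant ratios close to~$1$~\cite{KP18,SB26a}, and it remains open whether $b$ or $\gamma$ can be approximated within a constant factor. For $b$, Section~\ref{sec:parsing} loses only constant factors, and the greedy stage extends any set $S$ to a saturated one in at most $32\Phi(S)$ steps. It would therefore suffice to find a set $S$ with $|S|+\Phi(S)=O(b)$, and Lemma~\ref{lem:key} shows that one exists.

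We have made no attempt to optimize the constants or the running times. It would be interesting to obtain the same guarantee in near-linear time and compressed space, the setting in which the LZD and LZMW parsings are computed in~\cite{Badkobeh17}.

\end{document}
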